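\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{mainth}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{protocol}{Protocol}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\ent}{\mathsf{H}}
\newcommand{\info}{\mathsf{I}}
\newcommand{\otil}{\widetilde{O}}

\title{On the Round Complexity of Minimum Spanning Trees\\ and Threshold Expander Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider graph sketching with several rounds of adaptivity: each vertex knows its incident edges and broadcasts $\polylog n$ bits per round. One round suffices to find the connected components [Ahn, Guha, McGregor, SODA'12], and even an expander decomposition of any sparsity [Chen, Kapralov, Makarov, Mazzali, ICALP'24]. Sequences of decompositions are much less understood. The classical example is to decompose every threshold graph of a weighted graph. For connected components this is the minimum spanning tree problem. The best known protocols for it take $O(\log n/\log\log n)$ rounds, and that many passes are necessary in dynamic streams [Assadi, Kol, Zhang, STOC'24].

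We show that $O(\log\log n)$ rounds suffice, for the minimum spanning tree and for expander decompositions of all threshold graphs. The main tools are connectivity sketches of random vertex-induced subgraphs and a method that filters edges by sampling paths of length two.

We also prove that $\Omega(\log\log n)$ rounds are necessary, for arbitrary randomized protocols. More generally, for $\log^4 n\le b\le\sqrt n$, the round complexity of the minimum spanning tree in the broadcast congested clique with $b$-bit messages is $\Theta(\log(\log n/\log b))$.
\end{abstract}

\section{Introduction}

Partitioning a graph into well-connected pieces is a basic step in graph algorithms. The simplest such partition is into connected components. A more robust one is an $(\epsilon,\phi)$-expander decomposition (ED), in which every cluster induces a $\phi$-expander and at most an $\epsilon$ fraction of the edges run between clusters. Both can be recovered from a sketch in which each vertex summarizes its own edges in $\polylog n$ bits. For components this is the result of Ahn, Guha, and McGregor~\cite{AGM12a}. For EDs it was shown by Chen, Kapralov, Makarov, and Mazzali~\cite{CKMM24}, who removed the dependence on $\phi$ from the construction of~\cite{FKM23}.

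Applications usually need a sequence of decompositions, and then a single sketch may not be enough. For example, \cite{CKMM24} prove that decomposing the inter-cluster edges a second time brings back the dependence on $\phi$. The natural remedy is to sketch in several rounds, letting each round depend on the previous ones. How many rounds does a long sequence of decompositions require?

We answer this question for the oldest such sequence, the one behind Kruskal's algorithm. For a weighted graph $G$, the \emph{threshold graph} $G_{\le\theta}$ is the unweighted graph formed by the edges of weight at most $\theta$. The task is to decompose all threshold graphs. A minimum spanning forest (MSF) describes the connected components of all of them at once.

\subsection{Previous work}

We work in the distributed sketching model~\cite{BMN11}, whose multi-round version is the broadcast congested clique. In each round every vertex broadcasts at most $b$ bits, and $b$ is called the bandwidth.

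For $b=\polylog n$, an MSF can be found in $O(\log n/\log\log n)$ rounds, by Bor\r{u}vka's algorithm with several edges per vertex or by the sampling method of Karger, Klein, and Tarjan~\cite{KKT95}. Ahn, Guha, and McGregor~\cite{AGM12a} obtain this number of passes in dynamic streams with $\otil(n)$ space, and Assadi, Kol, and Zhang~\cite{AKZ24} prove that it is optimal there. Much faster algorithms exist in the unicast congested clique~\cite{LPPP05,JN18}, where a vertex can send a different message to each other vertex. With broadcasts, we know of no earlier bound below $O(\log n/\log\log n)$. Deterministic trade-offs for unweighted connectivity appear in~\cite{MT16,JN17}.

The known lower bounds come from connectivity. A one-round protocol needs $b=\Omega(\log^3 n)$~\cite{NY19,Yu21}, and Pai and Pemmaraju~\cite{PP20} prove bounds of the form $\Omega(\log n/b)$ on the number of rounds. Since connectivity has a one-round randomized protocol with $b=O(\log^3 n)$, it cannot yield a super-constant lower bound for randomized protocols at that bandwidth. To our knowledge, no such bound was known for MSF.

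\subsection{Our contribution}

\subsubsection*{Upper bound}

Our main result reduces the number of rounds exponentially.

\begin{mainth}[MSF algorithm]\label{th:msf}
For $\log^4 n\le b\le n$, there is a protocol with bandwidth $b$ that computes an MSF of any $n$-vertex weighted graph, with high probability, in $O\big(1+\log\frac{\log n}{\log b}\big)$ rounds.
\end{mainth}

In particular, $\log^4 n$ bits per message give $O(\log\log n)$ rounds. This does not contradict~\cite{AKZ24}, because the messages are not linear: a vertex may send its lightest edge with a given property. Combining Theorem~\ref{th:msf} with the decoder of~\cite{CKMM24} extends it from components to expanders.

\begin{mainth}[Threshold ED algorithm]\label{th:ed}
There are a constant $c>0$ and a protocol with bandwidth $\polylog n$ and $O(\log\log n)$ rounds such that the following holds. For any $\phi\le c/\log^2 n$, with high probability, the transcript can be decoded into an $(O(\phi\log n),\phi)$-ED of every threshold graph. The protocol does not depend on $\phi$.
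\end{mainth}

\subsubsection*{Lower bound}

Both results are optimal up to constant factors in the number of rounds.

\begin{mainth}[Round lower bound]\label{th:lb}
Let $n$ be sufficiently large and let $b\ge\log n$. Consider a protocol with bandwidth $b$ that succeeds with probability at least $2/3$.
\begin{enumerate}
\item If it computes an MSF, it uses more than $\log_5\frac{\log n}{\log b}-1$ rounds.
\item If it computes an $(\epsilon,\phi)$-ED of every threshold graph, where $n^{-2}\le\epsilon<1$ and $\phi>0$, it uses more than $\log_5\frac{\log(1/\epsilon)}{\log b}-2$ rounds.
\end{enumerate}
\end{mainth}

Thus the cost of one ED does not depend on the sparsity, while the cost of the threshold sequence does. We note two limits of these results. At bandwidth $\Theta(\log n)$ the lower bound applies, but our protocol does not improve on Bor\r{u}vka's $O(\log n)$ rounds. Also, we do not address the removal-based sequences of~\cite{CKMM24}.

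\subsection{Basic notation}

\paragraph{Model.} The input is a simple graph $G=(V,E)$ on $V=[n]$ with integer weights $w(e)\le\poly(n)$. Each vertex knows its incident edges and their weights. Vertices have public and private random coins, and local computation is unrestricted. Something is \emph{public} if it is determined by the messages and the public coins. The output must be public, and an MSF is output with its weights. A set of edges is \emph{locally known} if each vertex knows which of its edges belong to it.

Logarithms are in base $2$, and $\otil$ hides factors of $\polylog n$. ``With high probability'' (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$. If a message would exceed its stated length, the protocol fails.

\paragraph{Graphs.} For an edge set $H$, we write $H_{<t}$ for the graph on $V$ formed by the edges of $H$ of weight less than $t$. An edge set is \emph{$\Delta$-orientable} if it can be oriented with all out-degrees at most $\Delta$. A $\phi$-expander is a connected graph in which every cut has at least $\phi$ times as many edges as the smaller of the degree sums of its two sides.

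\section{Technical overview}

\subsection{A polynomial reduction in a constant number of rounds}

As in~\cite{KKT95}, the protocol maintains a set $H$ of published edges and ignores every edge whose endpoints are joined by a lighter path in $H$. The other unpublished edges are \emph{live}. We measure progress by a bound $\Delta$ such that the live edges are $\Delta$-orientable. Publishing a random sample of the live edges divides $\Delta$ by about $b$, which leads to $\log n/\log b$ rounds. We will instead pass from $\Delta$ to $\Delta^{0.95}$ in $O(1)$ rounds.

\paragraph{Windows.} Suppose that the degrees are at most $D$, and that the weight range splits into $K$ windows, each containing $D/K$ edges of every vertex. Suppose also that we knew a spanning forest of each window. An edge could then stay live only if its endpoints become connected during its own window. When this happens, the smaller of their two components doubles. So each vertex would be responsible for only $\log n$ windows, and $\Delta$ would drop to about $D/K$. The difficulty is that a vertex cannot afford $K$ connectivity sketches when $K$ is a power of $D$.

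\paragraph{Vertex sampling.} We let each vertex take part in a window only with a small probability $\rho$, and sketch the subgraph induced by the participants. Sketching random induced subgraphs is a known device~\cite{GMT15,FKN21,CKL22}. Call the resulting components \emph{blocks}. We show that the blocks capture the dense parts of the window: apart from an $\otil(1/\rho)$-orientable set of edges, the two endpoints of every edge are adjacent to a common block. It remains to connect the vertices to their adjacent blocks. Each vertex has too many of them to publish an edge to each.

\paragraph{Our contribution: sampling paths of length two.} A vertex adjacent to two blocks provides a path between them. Every vertex publishes a few random paths of this kind, which merges the blocks into classes. Each vertex then scans its edges in order and attaches itself whenever it meets a class more than twice as large as its current one. This costs $O(\log n)$ edges.

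Suppose that a vertex skips a block outside its current class. Then it offers a path from that block to a class of at least half the size. Had this path been sampled, the class of the block would have grown by a constant factor. Hence each block is skipped by few vertices. The same procedure, applied with single vertices as blocks, reduces the general case to the case of bounded degree.

\subsection{Hiding an instance for one round}

Given an instance that is hard for $r-1$ rounds, we pad every vertex so that it sees $K$ similar stars in $K$ consecutive weight windows. Only one window holds its true edges. The lighter stars go to private leaves and the heavier stars go to a common set of hubs, so the true instance is undisturbed. A vertex does not know the true window, and its first message carries only $b/K$ bits of information about its true edges. This is the round elimination idea of~\cite{MNSW98}, which also underlies~\cite{AKZ24}.

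The hubs see the heavier stars and could help to cancel them. Following~\cite{NY19}, we let many independent copies share the hubs, so that the hubs say almost nothing about a typical copy. As in~\cite{AKZ22}, this has to be shown for all rounds together. Each step raises the number of vertices to a constant power, which gives $\Omega(\log\log n)$ rounds.

\section{Preliminaries}

In Sections~3--6 we assume that the weights are distinct and lie in $[0,2^L)$, where $L=\Theta(\log n)$. This is arranged by breaking ties with the names of the endpoints.

\paragraph{Live edges.} The set $H\subseteq E$ consists of the edges that have been published with their weights. An edge $e=uv\notin H$ is \emph{live} if $u$ and $v$ lie in different components of $H_{<w(e)}$. The live edges are locally known, and their set only shrinks as $H$ grows. An unpublished edge that is not live is the heaviest edge of a cycle. Hence, once no edge is live, the MSF of $H$ is the MSF of $G$.

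\paragraph{Sketching primitives.} We use two known results.

\begin{fact}[\cite{AGM12a}]\label{fact:agm}
Let $F$ be a locally known subgraph on a public vertex set. There is a one-round protocol in which each vertex of $F$ sends $O(\log^3 n)$ bits, the other vertices send nothing, and a spanning forest of $F$ becomes public w.h.p.
\end{fact}

The weights of this forest can be published in one more round: root each tree and let every vertex send the weight of its parent edge.

\begin{fact}[\cite{BMN11,MT16}]\label{fact:recover}
A locally known $k$-orientable edge set can be made public, without weights, in one round with $O(k\log n)$ bits per vertex.
\end{fact}

Indeed, each vertex sends its degree and the first $2k$ power sums of the names of its neighbors, modulo a prime in $(n,2n]$. Some vertex has degree at most $2k$, and Newton's identities determine its neighbors. One removes this vertex, updates the sums, and repeats.

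\paragraph{Counting trials.} The next fact will be used with ``success'' meaning that some set grows by a constant factor.

\begin{fact}\label{fact:trials}
Consider a random process in which some steps are trials. Suppose that the past determines whether the next step is a trial, and that a trial succeeds with conditional probability at least $p$. If every execution has $O(\log n)$ successes, then w.h.p.\ there are $O(\log n/p)$ trials.
\end{fact}

\begin{proof}
Append independent dummy trials at the end of the process. The number of successes among the first $m$ trials dominates a binomial variable with parameters $m$ and $p$. Apply the Chernoff bound with $m=C\log n/p$ for a large constant $C$.
\end{proof}

\paragraph{Orienting and sampling.} The following two lemmas are variants of standard arguments~\cite{FT16,KKT95}.

\begin{lemma}[Finding an orientation]\label{lem:orient}
Suppose that the live edges are $\Delta$-orientable for a public $\Delta\ge1$. One round with bandwidth $O(\log^3 n)$ yields, w.h.p., a public ordering of $V$ in which every vertex has at most $16\Delta$ live edges to later vertices.
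\end{lemma}

\begin{proof}
Let $p=\min\{1,C\log n/\Delta\}$ for a large constant $C$. Using public coins, draw $\lceil\log n\rceil+1$ independent samples of the live edges at rate $p$. W.h.p.\ each sample is $O(\log n)$-orientable, so all of them can be made public by Fact~\ref{fact:recover}.

Let $U_1=V$. Let $U_{i+1}$ consist of the vertices of $U_i$ that have more than $8p\Delta$ neighbors in $U_i$ in the $i$-th sample. The set $U_i$ is independent of that sample. By the Chernoff bound, w.h.p.\ every vertex with at most $4\Delta$ live edges into $U_i$ is removed, and every removed vertex has at most $16\Delta$ such edges. The live graph on $U_i$ has average degree at most $2\Delta$, so $|U_{i+1}|\le|U_i|/2$. Thus all vertices are removed, and we order them by removal time.
\end{proof}

\begin{lemma}[Edge sampling]\label{lem:kkt}
If each live edge is published independently with probability $p$, then w.h.p.\ the edges that remain live are $O(\log n/p)$-orientable.
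\end{lemma}

\begin{proof}
Let $H'$ be the new published set, and expose the coins in order of weight. Call a previously live edge $e$ a trial for its endpoint $x$ if the endpoints of $e$ lie in different components of $H'_{<w(e)}$ and the component of $x$ is the smaller one, with ties broken by name. This depends only on lighter edges. Publishing $e$ at least doubles the component of $x$, so by Fact~\ref{fact:trials} each vertex has $O(\log n/p)$ trials. Every edge that remains live is a trial for one endpoint. Orient it away from that endpoint.
\end{proof}

\section{Sampling paths of length two}

In this section each vertex wants to be connected to many sets that are already connected. We show that a few edges per vertex meet most of these demands.

\begin{definition}[Blocks and links]
A \emph{block} is a public, named set $X\subseteq V$ with a time $\tau(X)$, such that $X$ lies in one component of $H_{<\tau(X)}$. A \emph{link} is a triple $\ell=(u,e,X)$, where $e$ is an edge from $u$ to a vertex of the block $X$. We say that $u$ holds the link, and write $X(\ell)=X$. The time of the link is $\tau(\ell)=\max\{\tau(X),w(e)+1\}$. A set $H'\supseteq H$ \emph{settles} the link if $u$ and $X$ lie in one component of $H'_{<\tau(\ell)}$.
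\end{definition}

\begin{lemma}[Settling lemma]\label{lem:settle}
Suppose that there are $\poly(n)$ blocks and that every vertex holds at most $\Lambda$ links. Let $1\le K\le\Lambda\le\poly(n)$ be public. Two rounds with bandwidth $O(\log^2 n)$ extend $H$ to a set $H'$ and classify each link as good, rising, or pending. W.h.p.\ the following hold.
\begin{enumerate}
\item The set $H'$ settles every good link. If $K=\Lambda$, it also settles every rising link.
\item Every vertex holds $O(\Lambda\log n/K)$ rising links.
\item Every block has $O(K\Lambda\log n)$ pending links.
\item Anyone who knows a link can compute its type.
\end{enumerate}
\end{lemma}

Order all links by time, breaking ties by a fixed rule, and write $\prec$ for this order. Publishing a link includes adding its edge to $H$.

\begin{protocol}[Settling links]\label{pr:settle}\leavevmode
\begin{enumerate}
\item Each vertex marks each of its links as an \emph{anchor} independently with probability $K/\Lambda$. For every pair $a\prec\ell$ of its links in which $a$ is an anchor, it publishes the pair $(a,\ell)$ independently with probability $1/(K\Lambda)$.

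For a link $\ell$, define a partition $\mathcal P_\ell$ of the blocks into classes: start from singletons, and merge the classes of $X(a)$ and $X(\ell')$ for every published pair $(a,\ell')$ with $\ell'\prec\ell$. The size of a class is its number of blocks.

\item Each vertex scans its links in order, keeping a \emph{current anchor} $a$, initially undefined. At the link $\ell$, let $s$ be the size of the class of $X(\ell)$ in $\mathcal P_\ell$. Let $s'$ be the size of the class of $X(a)$ in $\mathcal P_\ell$, or $0$ if $a$ is undefined.
\begin{itemize}
\item If $s>2s'$, then $\ell$ is \emph{rising}. If it is also an anchor, the vertex publishes it and makes it the current anchor.
\item If $s\le2s'$, then $\ell$ is \emph{good} when $X(\ell)$ and $X(a)$ are in the same class of $\mathcal P_\ell$, and \emph{pending} otherwise.
\end{itemize}
\end{enumerate}
\end{protocol}

\begin{proof}[Proof of Lemma~\ref{lem:settle}]
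W.h.p.\ a vertex has $O(K\log n)$ anchors, and so it publishes $O(\log n)$ pairs in the first round. During its scan, $s'$ never decreases and more than doubles whenever the current anchor changes. Hence it publishes $O(\log n)$ links in the second round. This gives the bandwidth. The type of a link depends only on the link and on what was published, which gives part~4.

\paragraph{Part 1.} Every published link is settled, so all rising links are settled when $K=\Lambda$. Let $\ell$ be a good link of $u$, with current anchor $a$. Since $a$ was published and $\tau(a)\le\tau(\ell)$, the vertex $u$ and the block $X(a)$ lie in one component of $H'_{<\tau(\ell)}$. Every merge that defines $\mathcal P_\ell$ comes from two published links of a single vertex, both of time at most $\tau(\ell)$. Their two blocks therefore lie in one component of $H'_{<\tau(\ell)}$. As $X(a)$ and $X(\ell)$ are in the same class, $\ell$ is settled.

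\paragraph{Parts 2 and 3.} Expose the coins in the order $\prec$. At the link $\ell$, expose its anchor coin and the coins of all pairs $(a,\ell)$. The partition $\mathcal P_\ell$, the current anchor, and the type of $\ell$ are determined before this step.

Fix a vertex. Each of its rising links is an anchor with conditional probability $K/\Lambda$, and only $O(\log n)$ of them are anchors. Part~2 follows from Fact~\ref{fact:trials}.

Fix a block $X$. Let $\ell$ be a pending link with $X(\ell)=X$, and let $a$ be the current anchor of its holder. The pair $(a,\ell)$ is published with conditional probability $1/(K\Lambda)$. If it is, the class of $X$ merges with a different class of at least half its size. This can happen only $O(\log n)$ times, so Fact~\ref{fact:trials} gives part~3.
\end{proof}

\section{Components of random vertex-induced subgraphs}

Let $F$ be a graph and let $Q$ be a set of its vertices. An edge $xy$ of $F$ is \emph{covered} by $Q$ if some component of $F[Q]$ contains both a neighbor of $x$ and a neighbor of $y$.

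\begin{lemma}[Vertex sampling]\label{lem:vertex}
Let $F$ have at most $n$ vertices, and let $Q$ contain each of them independently with probability $\rho$. W.h.p.\ the edges not covered by $Q$ are $O(\log^3 n/\rho)$-orientable.
\end{lemma}

\begin{proof}
Let $m=2\lceil\log n\rceil+3$. Let $Q^0=\emptyset$, and obtain $Q^{i+1}$ from $Q^i$ by adding an independent sample at rate $\rho/m$. We can couple these sets with $Q$ so that $Q^m\subseteq Q$.

Let $R_i(x)$ be the union of the components of $F[Q^i]$ that contain a neighbor of $x$. This set only grows with $i$. A neighbor $y$ of $x$ is \emph{bad for $x$ at level $i$} if
\[
R_i(x)\cap R_i(y)=\emptyset\qquad\text{and}\qquad |R_i(y)|\ge|R_i(x)|.
\]
If such a neighbor belongs to $Q^{i+1}$, then $R_{i+1}(x)$ contains $R_i(x)$, $R_i(y)$, and $y$. In that case $|R_{i+1}(x)|\ge\max\{1,2|R_i(x)|\}$.

Call a level $i\in\{0,\dots,m-1\}$ \emph{crowded} for $x$ if $x$ has more than $C(m/\rho)\log n$ bad neighbors at that level, where $C$ is a large constant. The bad neighbors are determined by $Q^i$. So w.h.p., for every $x$ and every level $i$ crowded for $x$, one of them enters $Q^{i+1}$. Consequently each vertex has at most $\log n+1$ crowded levels.

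Let $xy$ be an edge not covered by $Q$. Then $R_i(x)\cap R_i(y)=\emptyset$ at every level. By the choice of $m$, some level is crowded for neither endpoint. At that level one endpoint is bad for the other, and we orient the edge towards the bad one. Every out-degree is at most $m\cdot C(m/\rho)\log n$.
\end{proof}

\section{Round efficient filtering}

In Section~\ref{sec:bounded} we reduce the live edges of a graph of bounded degree. We prove Theorem~\ref{th:msf} in Section~\ref{sec:msf} and Theorem~\ref{th:ed} in Section~\ref{sec:ed}.

\subsection{Graphs of bounded degree}\label{sec:bounded}

\begin{lemma}[Filtering lemma]\label{lem:filter}
Let $F\subseteq E$ be locally known and have maximum degree at most a public number $D$, where $2\le D\le\poly(n)$. In $O(1)$ rounds with bandwidth $O(\log^4 n)$, one can extend $H$ so that w.h.p.\ the live edges of $F$ are $O(D^{7/8}\log^4 n)$-orientable.
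\end{lemma}

Set $h=D^{7/8}$ and $\rho=D^{-3/4}$. A \emph{window} is an interval $[i2^j,(i+1)2^j)\subseteq[0,2^L)$ with integers $i,j\ge0$. There are $L+1$ possible lengths, and windows of the same length are disjoint.

A vertex is \emph{heavy} in a window $I$ if it has at least $h$ edges of $F$ with weight in $I$. Each vertex is heavy in at most $(L+1)D^{1/8}$ windows. Let $F_I$ be the graph whose vertices are those heavy in $I$, and whose edges are the edges of $F$ between them with weight in $I$.

\begin{protocol}[Filtering]\label{pr:filter}\leavevmode
\begin{enumerate}
\item For each window $I$ in which it is heavy, a vertex joins a set $Q_I$ independently with probability $\rho$. It announces the windows that it joined.

\item Using Fact~\ref{fact:agm}, publish a spanning forest of every $F_I[Q_I]$, with its weights. For $I=[s,t)$, each component of $F_I[Q_I]$ becomes a block of time $t$.

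\item For each window $I$ and each edge $xy\in F_I$ with $y\in Q_I$, the vertex $x$ holds the link $(x,xy,X)$, where $X$ is the block of $I$ that contains $y$. Apply Lemma~\ref{lem:settle} with $K=\Lambda=CD^{1/4}\log n$, for a large constant $C$.

Let $H^1$ be the published set at this point, and let $c(x,t)$ be the component of $x$ in $H^1_{<t}$. The vertex $x$ \emph{doubles} in $[s,t)$ if $|c(x,t)|\ge2|c(x,s)|$.

\item For each window $I=[s,t)$ in which it doubles, $x$ checks whether some component of $H^1_{<s}$ makes up more than half of $c(x,t)$. If so, $x$ publishes its lightest edge into that component with weight in $I$, if it has one.
\end{enumerate}
\end{protocol}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
We first check the bandwidth. A vertex joins at most $\rho(L+1)D^{1/8}\le L+1$ windows in expectation, and so $O(\log n)$ windows w.h.p. Step~2 therefore costs $O(\log^4 n)$ bits. A vertex $x$ has at most $D(L+1)$ pairs $(xy,I)$ with $xy\in F_I$. Each pair gives a link independently with probability $\rho$, so w.h.p.\ $x$ holds at most $\Lambda$ links. Finally, a vertex doubles in at most $\log n$ windows of each length, so step~4 costs $O(\log^3 n)$ bits.

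Call an edge of $F_I$, where $I=[s,t)$, \emph{joined in $I$} if its endpoints are connected in $H^1_{<t}$.

\begin{claim}\label{cl:joined}
W.h.p.\ the edges that belong to some $F_I$ and are not joined in that window $I$ are $O(D^{7/8}\log^4 n)$-orientable.
\end{claim}

\begin{proof}
For each such edge choose one such window. Apply Lemma~\ref{lem:vertex} to each of the polynomially many nonempty graphs $F_I$. A vertex belongs to $O(D^{1/8}\log n)$ of them. So the edges not covered by their set $Q_I$ can be oriented with total out-degree
\[
O(D^{1/8}\log n)\cdot O(D^{3/4}\log^3 n)=O(D^{7/8}\log^4 n).
\]

Now let $xy\in F_I$ be covered by $Q_I$ but not joined in $I$. Both endpoints hold a link to a common block of $I$, and at least one of these links is not settled. Say that it is the link of $y$, and orient the edge from $x$ to $y$. The vertex $x$ holds at most $\Lambda$ links. By Lemma~\ref{lem:settle}, each of their blocks has $O(\Lambda^2\log n)$ unsettled links. Hence $x$ receives out-degree $O(\Lambda^3\log n)=O(D^{3/4}\log^4 n)$.
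\end{proof}

Consider an edge $e\in F$ that is live after step~4. If an endpoint is not heavy in $[0,2^L)$, orient $e$ away from it. This adds less than $h$ to each out-degree.

Otherwise, let $I=[s,t)$ be the shortest window that contains $w(e)$ and in which both endpoints are heavy. It has length at least $2$, because the weights are distinct and $h>1$. Some endpoint $y$ is not heavy in the half of $I$ that contains $w(e)$. We \emph{assign} $e$ to the pair $(y,I)$. Fewer than $2h$ edges are assigned to any pair. By Claim~\ref{cl:joined}, it remains to orient $e$ when it is joined in $I$.

\begin{claim}\label{cl:double}
If $e=xy$ is live after step~4, is assigned to $(y,I)$, and is joined in $I$, then $y$ doubles in $I$.
\end{claim}

\begin{proof}
Suppose not. Since $c(x,t)=c(y,t)$, the component $c(y,s)$ makes up more than half of $c(x,t)$. We have $x\notin c(y,s)$, because $e$ is live and $w(e)\ge s$. So $c(x,s)$ is less than half of $c(x,t)$, and $x$ doubles in $I$. In step~4, $x$ published an edge $e'$ into $c(y,s)$ with $w(e')\le w(e)$. Either $e'=e$, or $e'$ and a path inside $c(y,s)$ join $x$ to $y$ using published edges lighter than $e$. In both cases $e$ is not live, a contradiction.
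\end{proof}

Orient these edges away from $y$. A vertex doubles in $O(\log^2 n)$ windows, so this adds $O(h\log^2 n)$ to its out-degree. Summing the three contributions proves the lemma.
\end{proof}

\subsection{Computing the minimum spanning forest}\label{sec:msf}

\begin{lemma}[One phase]\label{lem:phase}
Suppose that the live edges are $\Delta$-orientable for a public $\Delta\in[2,n]$. In $O(1)$ rounds with bandwidth $O(\log^4 n)$, one can extend $H$ so that w.h.p.\ the live edges are $O(\Delta^{14/15}\log^5 n)$-orientable.
\end{lemma}

\begin{proof}
Compute an ordering by Lemma~\ref{lem:orient}. Make each single vertex a block of time $0$. For every live edge $uv$ with $u$ before $v$, let $u$ hold the link $(u,uv,\{v\})$. Apply Lemma~\ref{lem:settle} with $\Lambda=16\Delta$ and $K=\Delta^{1/15}$.

If the link of an edge $e$ is settled, then its endpoints are connected by published edges of weight at most $w(e)$. As the weights are distinct, $e$ is no longer live. So we need only consider rising and pending links.

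The edges of rising links are $O(\Delta^{14/15}\log n)$-orientable, by part~2 of Lemma~\ref{lem:settle}. Let $F$ be the set of edges of pending links. Both endpoints of an edge know its link, so $F$ is locally known by part~4. By part~3, its maximum degree is at most $D=O(\Delta^{16/15}\log n)$. After applying Lemma~\ref{lem:filter} to $F$, its live edges can be oriented with out-degree $O(D^{7/8}\log^4 n)=O(\Delta^{14/15}\log^5 n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:msf}]
Start with $H=\emptyset$ and $\Delta=n$. While $\Delta>b^{100}$, apply Lemma~\ref{lem:phase}. In this range $\Delta^{1/60}\ge\log^6 n$, so for large $n$ the new bound is at most $\Delta^{19/20}$. After $O(1+\log\frac{\log n}{\log b})$ phases we have $\Delta\le b^{100}$.

Next repeat the following step. Compute an ordering by Lemma~\ref{lem:orient}, and let each vertex publish each of its live edges to later vertices with probability $p=\min\{1,\sqrt b\log n/\Delta\}$. W.h.p.\ this takes $O(\sqrt b\log^2 n)=O(b)$ bits. If $p=1$, no live edge remains. Otherwise Lemma~\ref{lem:kkt} replaces $\Delta$ by $O(\Delta/\sqrt b)$. So after $O(1)$ repetitions no edge is live, and we output the MSF of $H$.

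Every message has $O(b)$ bits and can be spread over $O(1)$ rounds. A union bound over all steps gives the success probability.
\end{proof}

\subsection{Expander decompositions of all threshold graphs}\label{sec:ed}

A \emph{$k$-witness} of a graph $F$ is a subgraph that contains at least $\min\{k,|S|\}$ edges of $S$, for the edge set $S$ of every cut of $F$. A \emph{sampling chain} of $F$ is a sequence $F=F^0\supseteq F^1\supseteq\dots\supseteq F^{\lceil2\log n\rceil}$ in which each graph keeps every edge of the previous one independently with probability $1/2$.

\begin{theorem}[\cite{CKMM24}, with \cite{AGM12b}]\label{th:decoder}
There are $k,q=\polylog n$, a constant $c>0$, and a decoder with the following property. Let $F$ be an unweighted graph on $n$ vertices and let $\phi\le c/\log^2 n$. Given a $k$-witness of every graph in $q$ independent sampling chains of $F$, the decoder outputs an $(O(\phi\log n),\phi)$-ED of $F$ w.h.p.
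\end{theorem}

This is Theorem~1 of~\cite{CKMM24}, stated in terms of the data that its decoder reads from the sketch. Besides the witnesses, that decoder reads estimates of the edge connectivities, independent of the chains and accurate to a factor of $1\pm1/2$ (see their Section~4). They take these estimates from a spectral sparsifier but use only their accuracy. A cut sparsifier serves equally well, and \cite{AGM12b} construct one from the witnesses of one further chain.

\begin{proof}[Proof of Theorem~\ref{th:ed}]
We may assume $k\ge2$. Draw $q$ sampling chains of $G$ with public coins. For each graph $G'$ in these chains, draw $O(k\log n)$ independent subgraphs by keeping each edge with probability $1/k$. Compute the MSFs of all these subgraphs in parallel by Theorem~\ref{th:msf}. This takes $O(\log\log n)$ rounds with bandwidth $\polylog n$.

Let $W$ be the union of the forests obtained for $G'$. Suppose that an edge $e$ is among the $k$ lightest edges of some cut of $G'$, and fix one such cut. With probability at least $\frac1k(1-\frac1k)^{k-1}\ge\frac1{3k}$, a given subgraph contains $e$ and no lighter edge of that cut. In that case $e$ is in its MSF. Hence w.h.p.\ $W$ contains every such edge $e$.

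It follows that $W_{\le\theta}$ is a $k$-witness of $G'_{\le\theta}$ for every $\theta$. Restricting the chains to weights at most $\theta$ gives independent sampling chains of $G_{\le\theta}$. Apply Theorem~\ref{th:decoder} to each of the at most $n^2$ distinct threshold graphs, and take a union bound.
\end{proof}

\section{Lower bound on the number of rounds}

We prove the lower bound for an easier task. An instance consists of a weighted graph and a \emph{query} $(x,y,\theta)$. The vertices do not see the query. After the last round, a referee receives the transcript, the public coins, and the query, and guesses whether $x$ and $y$ are connected in $G_{\le\theta}$. Weights need not be distinct in this section. We write $\ent$ for entropy and $\info$ for mutual information, in bits. By Pinsker's inequality, two distributions with KL divergence at most $\delta^2$ have total variation distance at most $\delta$.

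Fix $r\ge1$ and the bandwidth $b$, and let $a=400r^3b$.

\subsection{Hard distribution}

We define distributions $\mu_0,\dots,\mu_r$, where $\mu_j$ has $n_j$ vertices and weights in $[W_j]$. In $\mu_0$ there are two vertices, joined with probability $1/2$ by an edge of weight $1$, and the query is $(1,2,1)$. Thus $n_0=2$ and $W_0=1$.

Suppose that $\mu_{j-1}$ is defined, and write $m=n_{j-1}$ and $W=W_{j-1}$. The \emph{star} of a vertex $u\in[m]$ is the function that maps each $v\ne u$ to the weight of $uv$, or to $0$ if that edge is absent. Let $\nu_u$ be its distribution under $\mu_{j-1}$. Set $K=am$ and $T=aKm$.

\begin{definition}[Distribution $\mu_j$]
There are three kinds of vertices:
\begin{itemize}
\item \emph{core vertices} $(c,u)\in[T]\times[m]$;
\item \emph{leaves} $(c,u,k,v)\in[T]\times[m]\times[K]\times[m]$;
\item \emph{hubs} $(k,v)\in[K]\times[m]$.
\end{itemize}
The core vertices and leaves with first coordinate $c$ form \emph{copy $c$}. Let $n_j$ be the total number of vertices. They receive their names from a uniformly random bijection $\pi$ onto $[n_j]$.

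Choose $J\in[K]$ uniformly. Independently for each $c$, draw an instance $(G_c,q_c)\sim\mu_{j-1}$. Let $S_{c,u,J}$ be the star of $u$ in $G_c$, and draw $S_{c,u,k}\sim\nu_u$ independently for all $u$ and all $k\ne J$. For $v\ne u$, define
\[
\operatorname{target}(c,u,k,v)=
\begin{cases}
\text{the leaf }(c,u,k,v)&\text{if }k<J,\\
\text{the core vertex }(c,v)&\text{if }k=J,\\
\text{the hub }(k,v)&\text{if }k>J.
\end{cases}
\]
Whenever $S_{c,u,k}(v)>0$, join $(c,u)$ to this target by an edge of weight $(k-1)W+S_{c,u,k}(v)$. An edge with $k=J$ is specified by both endpoints, consistently, and is added once.

Finally, choose $c\in[T]$ uniformly. If $q_c=(x,y,\theta)$, the query is $(\pi(c,x),\pi(c,y),(J-1)W+\theta)$.
\end{definition}

At the threshold of the query, no hub has an edge and every leaf has at most one. Hence the answer equals the answer of $(G_c,q_c)$.

We have $n_j=Tm+TKm^2+Km\le3a^3m^5$, so $an_j\le(an_{j-1})^5$. Therefore
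\begin{equation}\label{eq:size}
n_r\le(2a)^{5^r}.
\end{equation}
Also $W_j=KW_{j-1}\le n_j$, by induction.

\begin{lemma}[Round elimination]\label{lem:elim}
Let $1\le j\le r$. If a $j$-round protocol with bandwidth $b$ succeeds on $\mu_j$ with probability $p$, then a $(j-1)$-round protocol with bandwidth $b$ succeeds on $\mu_{j-1}$ with probability at least $p-\frac1{10r}$.
\end{lemma}

We prove the lemma in the next two subsections. By averaging, we may assume that the given protocol is deterministic. We also take all messages to have exactly $b$ bits.

\subsection{Removing the hubs and the other copies}

Let $R=(\pi,J)$, and let $Z_c$ consist of $(G_c,q_c)$ and all the stars $S_{c,u,k}$. Given $R$, the variables $Z_1,\dots,Z_T$ are independent. Let $\Pi^i$ denote all messages of round $i$, and let $\Pi$ be the whole transcript. Let $M_c^i$ denote the messages of copy $c$ in round $i$. They are a function of $(R,Z_c,\Pi^{<i})$. Define
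\[
\gamma_c=\sum_{i=1}^j\info(Z_c;\Pi^i\mid R,\Pi^{<i},M_c^i).
\]

\begin{claim}\label{cl:hubs}
We have $\frac1T\sum_c\gamma_c\le\frac1{(20r)^2}$.
\end{claim}

\begin{proof}
By the chain rule,
\[
\info(Z_c;\Pi\mid R)=\gamma_c+\sum_i\ent(M_c^i\mid R,\Pi^{<i}).
\]
The hubs send at most $rKmb$ bits in total. Using the independence of the copies and then subadditivity of entropy,
\[
\sum_c\info(Z_c;\Pi\mid R)\le\info(Z_1,\dots,Z_T;\Pi\mid R)\le\ent(\Pi\mid R)\le rKmb+\sum_{c,i}\ent(M_c^i\mid R,\Pi^{<i}).
\]
Thus $\sum_c\gamma_c\le rKmb$, and $rKmb/T=rb/a=1/(20r)^2$.
\end{proof}

Consider the following \emph{single-copy experiment}. Draw $c$, $R$, and $Z_c$ as in $\mu_j$. In round $i$, compute $M_c^i$ by the protocol. Then draw the rest of $\Pi^i$ from its true conditional distribution given $(R,\Pi^{<i},M_c^i)$, without looking at $Z_c$. Here and below, an undefined conditional distribution is replaced by an arbitrary one.

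By the chain rule for KL divergence, the divergence of the true distribution of $(c,R,Z_c,\Pi)$ from its distribution in this experiment is $\frac1T\sum_c\gamma_c$. This tuple determines the query, the answer, and the referee's guess. By Claim~\ref{cl:hubs}, the referee is correct in the single-copy experiment with probability at least $p-\frac1{20r}$.

\subsection{Removing the first round}

We now work in the single-copy experiment and drop the index $c$ from the stars. Let
\[
\Gamma=\big(c,\pi,J,(S_{u,k})_{u\in[m],\,k<J}\big),\qquad Y_u=(S_{u,k})_{k>J}.
\]
The variable $\Gamma$ is independent of $(G_c,q_c)$ and determines the inputs of the leaves of copy $c$. Let $N_u$ be the first message of the core vertex $(c,u)$. It is a function of $(\Gamma,S_{u,J},Y_u)$.

\begin{claim}\label{cl:first}
For every $u$, we have $\info(N_u;S_{u,J}\mid\Gamma)\le b/K$.
\end{claim}

\begin{proof}
Let $\Xi$ be the list consisting of the name of $(c,u)$ and the names of $\operatorname{target}(c,u,k,v)$ for all $k\in[K]$ and $v\ne u$. For every value of $J$ these vertices are distinct. So $\Xi$ is a uniformly random list of distinct names, independent of $J$. The stars $S_{u,1},\dots,S_{u,K}$ are independent samples from $\nu_u$, and they are independent of $(\Xi,J)$. The input of $(c,u)$, and hence $N_u$, is a fixed function of $\Xi$ and these stars.

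Given $(\Xi,J,S_{u,<J})$, the rest of $\Gamma$ is independent of $(S_{u,k})_{k\ge J}$. Therefore
\[
\info(N_u;S_{u,J}\mid\Gamma)=\info(N_u;S_{u,J}\mid\Xi,J,S_{u,<J})
=\frac1K\sum_{k=1}^K\info(N_u;S_{u,k}\mid\Xi,S_{u,<k})\le\frac{\ent(N_u)}K\le\frac bK.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
Given an instance from $\mu_{j-1}$, treat it as $(G_c,q_c)$ and proceed as follows.
\begin{enumerate}
\item With public coins, draw $\Gamma$. Then draw each $N_u$ independently from its distribution given $\Gamma$.
\item Each vertex $u$ knows $S_{u,J}$. It privately draws $Y_u$ from its distribution given $(\Gamma,S_{u,J},N_u)$.
\item Continue the single-copy experiment, taking the $N_u$ as the first messages of the core vertices. In rounds $2,\dots,j$, vertex $u$ sends the messages of $(c,u)$. Everyone computes the messages of the leaves of copy $c$, and all other messages are drawn with public coins.
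\end{enumerate}
This uses $j-1$ rounds with bandwidth $b$. The referee translates its query using $\Gamma$ and answers as before.

In the single-copy experiment, the pairs $(N_u,Y_u)$ are independent given $(\Gamma,G_c,q_c)$, and the distribution of the $u$-th pair depends only on $(\Gamma,S_{u,J})$. The new protocol differs only in drawing $N_u$ given $\Gamma$ instead of given $(\Gamma,S_{u,J})$. So the KL divergence of the single-copy experiment from the new protocol is
\[
\sum_u\info(N_u;S_{u,J}\mid\Gamma)\le\frac{mb}K=\frac ba\le\frac1{(20r)^2},
\]
by Claim~\ref{cl:first}. The success probability drops by at most another $\frac1{20r}$.
\end{proof}

\subsection{Proving the lower bound}

\begin{proof}[Proof of Theorem~\ref{th:lb}]
With no rounds, the referee succeeds on $\mu_0$ with probability $1/2$. Applying Lemma~\ref{lem:elim} $r$ times shows that every $r$-round protocol with bandwidth $b$ succeeds on $\mu_r$ with probability at most $1/2+1/10<2/3$. The same holds after adding isolated vertices, since anyone can compute their messages.

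Suppose that a protocol as in the theorem uses $r$ rounds. Clearly $r\ge1$, and we may assume $r\le\log n$. For large $n$ we then have $2a=800r^3b\le b^5$, so \eqref{eq:size} gives $n_r\le b^{5^{r+1}}$.

An MSF determines the answer to every query. If the protocol computes an MSF, we must therefore have $n<b^{5^{r+1}}$. This is part~1.

For part~2, suppose that $b^{5^{r+2}}\le1/\epsilon$. Then $n_r^2\le1/\epsilon\le n^2$. So the graphs of $\mu_r$ fit on $n$ vertices, and each has fewer than $1/\epsilon$ edges. An $(\epsilon,\phi)$-ED of one of their threshold graphs has no inter-cluster edge and has connected clusters. It is thus the partition into connected components, which again answers every query. This contradiction shows that $b^{5^{r+2}}>1/\epsilon$, which is part~2.
\end{proof}

\end{document}
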